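# Discrete NLS solitons at every coupling: transversality, uniqueness and stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, at every frequency and coupling, the ground state of the focusing cubic discrete nonlinear Schrödinger equation on $\mathbb Z$ is unique, site-centred, nondegenerate and orbitally stable. The bond-centred soliton is always unstable, and the Peierls–Nabarro barrier never vanishes. We deduce an unconditional classification of the spectrally stable well-separated multi-pulses. The main tool is a Leibniz inequality for the band-limited derivative, which determines the sign of an exponentially small separatrix splitting without asymptotic analysis. It also shows that the primary symmetric homoclinic orbits of the area-preserving Hénon map are transversal for all parameters.

## 1. Introduction

Standing waves $e^{i\omega t}u$ of the discrete nonlinear Schrödinger equation (DNLS)
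$$i\dot\psi+d\,\Delta\psi+|\psi|^2\psi=0,\qquad (\Delta\psi)_n=\psi_{n+1}-2\psi_n+\psi_{n-1},$$
depend, up to scaling, only on $\omega/d$. We set $d=1$, so that $\omega\in(0,\infty)$ covers all positive couplings. Put
$$A=-\Delta+\omega,\qquad a=2+\omega .$$
More generally, we study
$$Au=f(u),\qquad f(u)=\sum_{j\ge2}f_ju^j\ \text{ entire},\quad f_j\ge0,\quad f\not\equiv0, \tag{1.1}$$
on $\Lambda_+=\mathbb Z$ or $\Lambda_-=\mathbb Z+\frac12$. A *soliton* is a positive even $\ell^2$ solution that is nonincreasing in $|x|$. It is *on-site* on $\Lambda_+$ and *off-site* on $\Lambda_-$. Solitons are orbits homoclinic to the origin of the area-preserving map
$$(u,v)\mapsto(v,\ av-f(v)-u). \tag{1.2}$$
Such an orbit is transversal exactly when $L=A-f'(u)$ has trivial kernel in $\ell^2$. We write $n(L)$ for the number of negative eigenvalues of $L$.

### Previous results

Existence is known for all $\omega$. Weinstein [23] constructed ground states, and Herrmann [11] constructed on-site and off-site waves. The finer properties have been accessible only in restricted regimes or under hypotheses.

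* For large $\omega$, existence, nondegeneracy and stability follow by perturbation from the uncoupled lattice [18, 20].
* For small $\omega$, both branches were constructed in [3, 12]. Jenkinson and Weinstein [12] proved an exponentially small *upper* bound for their energy difference, the Peierls–Nabarro barrier. The eigenvalue of $L$ that distinguishes the branches is of order $e^{-\pi^2/\sqrt\omega}$, up to powers of $\omega$, according to formal asymptotics [17] and multiprecision computation [15]. Baldomá, Gil-Rams and Martín [2] prove transversality in this regime for a class of maps including $f(u)=u^p$, provided a certain constant is nonzero.
* For general $\omega$, the stability theorems of Stefanov, Ross and Kevrekidis [21] assume nondegeneracy conditions. That minimizers are site-centred is a numerical observation there.
* Parker, Kevrekidis and Sandstede [19] construct well-separated multi-pulses and locate their small eigenvalues. Their DNLS results use transversality of the single pulse, which is not proved, and the slope condition $\partial_\omega\|q\|^2>0$, which is assumed on numerical evidence.
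* For the Hénon map $x_{n+1}=b-x_n^2-x_{n-1}$, Devaney and Nitecki [5] conjectured a transversal homoclinic point for all $b>-1$. Devaney [4] obtained a topological crossing, which gives chaotic dynamics but not transversality of the primary orbit. Kirchgraber and Stoffer [14] proved transversality for $b\ge0.265625$, and for $b\ge-0.866$ with computer assistance. For the limit $b\to-1$, see [6].

### New results

**Theorem 1 (transversality and uniqueness).** *For every $\omega>0$, equation (1.1) has an on-site soliton $q^+$ and an off-site soliton $q^-$ at which $L$ is invertible, with $n(L)=1$ and $n(L)=2$ respectively. Both are therefore transversal homoclinic orbits of (1.2). If $f(u)=u^p$ with $p\ge2$ an integer, they are the only solitons, and they depend analytically on $\omega$.*

The substitution $u=x+1+\sqrt{1+b}$ turns the Hénon map into (1.2) with $f=u^2$ and $\omega=2\sqrt{1+b}$. Thus **its two primary symmetric homoclinic orbits are transversal for every $b>-1$.**

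**Theorem 2 (ground states).** *Let $f(u)=u^p$ with $p\ge2$ an integer, and let $\omega>0$. The minimizers of*
$$J(u)=\langle Au,u\rangle/\|u\|_{p+1}^2\qquad\text{on }\ell^2(\mathbb Z;\mathbb C)\setminus\{0\}$$
*are exactly the nonzero multiples of translates of $q^+$. In particular $J(q^-)>J(q^+)$.*

**Theorem 3 (stability).** *For the cubic DNLS,*
$$\partial_\omega\|q^+_\omega\|_2^2>0\qquad\text{for every }\omega>0,$$
*and $e^{i\omega t}q_\omega^+$ is orbitally stable in $\ell^2$. Every mass $\mu>0$ equals $\|q_\omega^+\|_2^2$ for exactly one $\omega$. Up to phase and translation, this $q^+_\omega$ is the unique minimizer of $H(u)=\|\nabla u\|_2^2-\frac12\|u\|_4^4$ at mass $\mu$.*

So the Peierls–Nabarro barrier is strictly positive both at fixed frequency and at fixed mass. Theorems 1 and 3 also prove the two properties on which the DNLS results of [19] rest.

Next take centres $x_1<\dots<x_m$ in $\frac12\mathbb Z$ and signs $s_j=\pm1$. Let $Q_j=q^\pm(\cdot-x_j)$ if $x_j\in\Lambda_\pm$. Each $Q_j$ is a sequence on $\mathbb Z$.

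**Theorem 4 (multi-pulses).** *Consider the cubic DNLS, and fix any $\omega>0$ and $m\ge1$. If the gaps $x_{j+1}-x_j$ are sufficiently large, there is a unique real standing wave $\phi$ near $\sum s_jQ_j$. It is spectrally stable if and only if all $x_j$ are integers and the signs alternate. In every other case it has a positive real eigenvalue and is orbitally unstable. In particular, $q^-$ is unstable for every $\omega$.*

The slope condition depends on the power: numerically it fails for $p=4$ at intermediate $\omega$ [21]. We do not treat noninteger powers, and we do not decide the nonlinear stability of alternating multi-pulses.

Fourier positivity has been used before in stability theory, notably by Albert [1]. The new ingredients here are the sign of the defect in the Leibniz rule (Section 2) and a sum-of-squares estimate valid for all $\omega$ (Section 6). No computer assistance is used.

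## 2. A Leibniz inequality

Fix $\varepsilon=\pm1$. For $u\in\ell^2(\Lambda_\varepsilon)$ let $\hat u(k)=\sum_xu_xe^{-ikx}$. Then
$$\hat u(k+2\pi)=\varepsilon\hat u(k),\qquad \widehat{uv}(k)=\frac1{2\pi}\int_{-\pi}^{\pi}\hat u(l)\hat v(k-l)\,dl. \tag{2.1}$$
The operator $A$ has symbol $a-2\cos k$. Define the band-limited derivative $D$ by $\widehat{Du}(k)=k\hat u(k)$ for $|k|<\pi$. It is bounded and commutes with $A$. We use two closed convex cones in $\ell^2(\Lambda_\varepsilon;\mathbb C)$:
$$\mathcal K=\{u\text{ even}:\ \hat u\ge0\text{ and nonincreasing on }(0,\pi)\},\qquad
\mathcal O=\{v\text{ odd}:\ \hat v\ge0\text{ on }(0,\pi)\}.$$

**Lemma 2.1.** *Let $u,v\in\mathcal K$.*

*(a) $A^{-1}u\in\mathcal K$ and $uv\in\mathcal K$.*

*(b) On the Fourier transforms of odd sequences, restricted to $(0,\pi)$, multiplication by $u$ acts by a symmetric nonnegative kernel. In particular $u\,\mathcal O\subset\mathcal O$.*

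*(c) The odd sequence $C(u,v)=D(uv)-u\,Dv-v\,Du$ satisfies*
$$\varepsilon\,\widehat{C(u,v)}(k)=\int_{\pi-k}^{\pi}\hat u(l)\,\hat v(2\pi-k-l)\,dl\ \ge0,\qquad 0<k<\pi. \tag{2.2}$$

*Proof.* (a) The function $1/(a-2\cos k)$ is positive and decreasing on $(0,\pi)$, which gives the first claim.

For the second, the layer-cake formula reduces us to $\hat u=1_{|k|<b}$ and $\hat v=1_{|k|<c}$ on $(-\pi,\pi)$, with $c\le b\le\pi$. On $[0,\pi]$ we then have
$$2\pi\,\widehat{uv}(k)=G(k)+\varepsilon G(2\pi-k),\qquad G(k)=\min\{2c,(b+c-k)_+\}.$$
For $\varepsilon=-1$ this is nonnegative and nonincreasing, because $G$ is nonincreasing. For $\varepsilon=1$, the second term has slope at most $1$ and vanishes unless $2\pi-b-c<k\le\pi$. For those $k$ we have $b-c<k<b+c$, so the first term has slope $-1$.

(b) The kernel is $[\hat u(|k-l|)-\hat u(k+l)]/2\pi$. It is nonnegative if $k+l\le\pi$. If $k+l>\pi$, use $\hat u(k+l)=\varepsilon\hat u(2\pi-k-l)$ and $|k-l|\le2\pi-k-l<\pi$.

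(c) Apply (2.1) to each of the three terms. If $k-l<\pi$, the multipliers add up to $k-l-(k-l)=0$. If $k-l>\pi$, then $\widehat{Dv}(k-l)=(k-l-2\pi)\hat v(k-l)$, and they add up to $2\pi$. Hence
$$\widehat{C(u,v)}(k)=\int_{-\pi}^{k-\pi}\hat u(l)\hat v(k-l)\,dl.$$
Substitute $l\mapsto-l$ and use evenness and (2.1). ∎

Every $\ell^2$ solution of (1.1) decays exponentially, since the origin is a saddle of (1.2).

**Proposition 2.2.** *Let $u\in\mathcal K\setminus\{0\}$ solve (1.1). If $\varepsilon=1$, then $\langle Lv,v\rangle>0$ for every odd $v\neq0$. If $\varepsilon=-1$, then $\langle L\,Du,Du\rangle<0$.*

*Proof.* Each $u^j$ lies in $\mathcal K\setminus\{0\}$ and has an analytic Fourier transform. That transform is therefore strictly positive on $[0,\pi)$.

Let $R_j=D(u^j)-ju^{j-1}Du$. Then
$$R_1=0,\qquad R_{j+1}=C(u,u^j)+uR_j .$$
By Lemma 2.1 and induction, $\varepsilon\hat R_j>0$ on $(0,\pi)$ for all $j\ge2$. Applying $D$ to (1.1) gives
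$$L\,Du=Df(u)-f'(u)Du=\sum_jf_jR_j=:R,\qquad \varepsilon\hat R>0\ \text{ on }(0,\pi).$$
Also $g:=\widehat{Du}=k\hat u>0$ on $(0,\pi)$. Parseval's identity now settles the case $\varepsilon=-1$.

Let $\varepsilon=1$. Since $f'(u)\in\mathcal K$, it acts on odd sequences by a symmetric kernel $W\ge0$. We have
$$2|\hat v(k)\hat v(l)|\le\frac{g(l)}{g(k)}|\hat v(k)|^2+\frac{g(k)}{g(l)}|\hat v(l)|^2 .$$
Hence, for odd $v\ne0$,
$$\pi\langle Lv,v\rangle\ge\int_0^\pi\frac{(a-2\cos k)g-Wg}{g}\,|\hat v|^2\,dk=\int_0^\pi\frac{\hat R}{g}\,|\hat v|^2\,dk>0.\qquad∎$$

## 3. Existence and transversality

### Solitons in the Fourier cone

As in [11], we work in an invariant cone. Let $\mathcal C$ consist of those $u\in\mathcal K$ that are nonnegative and nonincreasing in $|x|$. This closed convex cone contains $\delta_0$ if $\varepsilon=1$, and $\delta_{1/2}+\delta_{-1/2}$ if $\varepsilon=-1$.

The operator $A^{-1}$ is convolution with a positive multiple of $\rho^{|n|}$, where $\rho+1/\rho=a$ and $0<\rho<1$. It therefore preserves nonnegative symmetric nonincreasing sequences. With Lemma 2.1(a), this shows that $u\mapsto A^{-1}f(u)$ preserves $\mathcal C$.

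Let $F(u)=\int_0^uf$ and $S(u)=\frac12\langle Au,u\rangle-\sum F(u_x)$. For $u\in\mathcal C\setminus\{0\}$, the function $s\mapsto S(su)$ has exactly one critical point on $(0,\infty)$, a nondegenerate maximum. Let $\mathcal N$ be the set of $u\in\mathcal C\setminus\{0\}$ for which this point is $s=1$. On $\mathcal N$ we have $\langle Au,u\rangle=\sum u_xf(u_x)$, so
$$S(u)\ge\tfrac16\langle Au,u\rangle,\qquad f(\|u\|_\infty)\ge\omega\|u\|_\infty .$$

A minimizing sequence $u^{(i)}$ for $S|_{\mathcal N}$ is thus bounded in $\ell^2$, and its central values are bounded below. By monotonicity, $u^{(i)}_x\le C(1+|x|)^{-1/2}$. A subsequence converges weakly to some $u\in\mathcal C\setminus\{0\}$. Since $F(u)=O(u^3)$, dominated convergence gives
$$S(su)\le\liminf S(su^{(i)})\le\inf_{\mathcal N}S\qquad\text{for all }s>0.$$
After rescaling, $u$ is therefore a minimizer on $\mathcal N$.

Put $v=A^{-1}f(u)-u$. Then $u+\tau v\in\mathcal C$ for $0\le\tau\le1$. The derivative of $\max_sS(s(u+\tau v))$ at $\tau=0$ must be nonnegative, and it equals $S'(u)v=-\langle Av,v\rangle$. Hence $v=0$, and $u=A^{-1}f(u)>0$ is a soliton in $\mathcal K$. We call it $q^\pm$.

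### Monotone tails

Let $U$ solve (1.1) pointwise on $\mathbb Z$, with
$$U_0\ge U_1\ge U_2\ge\cdots>0,\qquad U_n\to0\quad(n\to+\infty). \tag{3.1}$$
Then $U_n>U_{n+1}$ for $n\ge1$. Indeed, $U_n=U_{n+1}$ forces $U_{n-1}=U_{n+2}$. Four consecutive values are then equal, so $U$ is constant, which is impossible.

Set $w_n=U_{n-1}-U_n$ and $L=A-f'(U)$. By strict convexity of $f$,
$$(Lw)_n=f(U_{n-1})-f(U_n)-f'(U_n)w_n\ge0\qquad(n\ge1), \tag{3.2}$$
with strict inequality for $n\ge2$. Use $2|v_nv_{n+1}|\le\frac{w_{n+1}}{w_n}|v_n|^2+\frac{w_n}{w_{n+1}}|v_{n+1}|^2$ and $w_1\ge0$. For every $v\neq0$ supported in $n\ge2$, this gives
$$\langle Lv,v\rangle\ge\sum_{n\ge2}\frac{(Lw)_n}{w_n}|v_n|^2>0 . \tag{3.3}$$

### The Morse indices

At a soliton, the essential spectrum of $L$ is $[\omega,\omega+4]$. Suppose the form of $L$ is strictly positive on a subspace of codimension $j$ and strictly negative on a subspace of dimension $j$. Then $n(L)=j$ and $L$ is invertible. The soliton itself is a negative direction, because $f(u)<uf'(u)$ for $u>0$.

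At $q^+$, consider the subspace $\{v_0=0\}$. There the form splits into two half-line forms, each equal to half the form of an odd sequence. It is strictly positive by Proposition 2.2. So $j=1$.

At $q^-$, the form is strictly positive on $\{v_{1/2}=v_{-1/2}=0\}$, by (3.3) and reflection. It is strictly negative on the span of the even sequence $q^-$ and the odd sequence $Dq^-$, by Proposition 2.2. So $j=2$.

This proves the existence and transversality assertions of Theorem 1.

## 4. Uniqueness of solitons

Let $f=u^p$. We use Poincaré's parametrization of the stable manifold. There is an analytic function $\mathcal U(z)=z+O(z^2)$ on $\mathbb R$ such that the solutions of (1.1) tending to $0$ at $+\infty$ are exactly $U_n(z)=\mathcal U(\rho^nz)$. Positive tails correspond to $z>0$. The sequence $\psi_n=\partial_zU_n$ solves $L\psi=0$, decays, and is positive for large $n$.

Suppose $U(z)$ satisfies (3.1). For any sequence $v$ bounded at $+\infty$, Green's identity reads
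$$\sum_{n>N}\psi_n(Lv)_n=v_{N+1}\psi_N-v_N\psi_{N+1}. \tag{4.1}$$
With $v=w$, (3.2) and downward induction on $N$ give $\psi_N>0$ for all $N\ge1$. With $v=U$ and $N=0$, the inequalities $(LU)_n<0$ then give
$$U_1\psi_0<U_0\psi_1,\qquad\text{that is,}\qquad \partial_z(U_1/U_0)>0. \tag{4.2}$$

**Off-site solitons.** Let $I=\{z>0:U_0>U_1>U_2>\cdots\}$. This set is open and contains all small $z>0$. If $z\notin I$ satisfies (3.1), then $U_0=U_1>U_2>\cdots$. By (4.2), points just to the left of $z$ belong to $I$, and points just to the right do not.

Every positive boundary point of $I$ is of this kind. Hence $I$ is a single interval $(0,z^*)$, and $z^*$ is the only parameter giving an off-site soliton.

**On-site solitons.** These are strictly decreasing on $n\ge0$, since three equal consecutive values force a constant solution. They therefore correspond to the zeros in $I$ of
$$\Theta(z)=U_1-U_{-1}=2U_1-aU_0+U_0^p .$$
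As $I$ is an interval, it suffices to show that $\Theta'>0$ at each zero. At a zero put
$$m=p-1,\quad t=U_1/U_0,\quad Y=U_0^m=a-2t,\quad \Sigma=1+t+\dots+t^{m-1},\quad \zeta=\psi_0/\psi_1 .$$
Then $\Theta'/\psi_1=2+(mY-2t)\zeta$.

The ratio $U_2/U_1$ equals $U_1/U_0$ evaluated at $\rho z$, so it is less than $t$ by (4.2). The equation at $n=1$ says $U_2/U_1+1/t=Y(1-t^m)+2t$. Together with $a>2$, this gives
$$2(1-t)<Y<\frac{1+t}{t\Sigma}. \tag{4.3}$$
Apply (4.1) with $N=0$ and $v=w$, noting that $w_0=-w_1$. Together with (4.2), this gives
$$X-1<\zeta<1/t,\qquad X:=(Lw)_1/w_1=Y(\Sigma-mt^m)\ge0 .$$

If $mY\le2t$, the upper bound on $\zeta$ gives $\Theta'>0$. Otherwise it suffices to exclude
$$(1-X)(mY-2t)\ge2. \tag{4.4}$$
Assume (4.4). Then $X<1$ and $mY\ge2(1+t)$. Let $\theta=t^{m/2}$. The AM–GM inequality gives $\Sigma\ge m\theta/\sqrt t$, so by (4.3),
$$2(1+t)\le mY<\frac{1+t}{\theta\sqrt t}\le1+\theta^{-2}.$$
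In particular $\theta\sqrt t<\frac12$. We also have $Y\Sigma>2(1-\theta^2)$ and $Y\Sigma\ge4\theta$. Therefore
$$X\ge Y\Sigma\,(1-\theta\sqrt t)\ge\max\{2(1-\theta^2),4\theta\}\cdot\max\{1-\theta,\tfrac12\}.$$
If $\theta\le\frac13$, then $X>1$. If $\theta\ge\frac13$, then $X\ge\frac89$ and $mY<10$. Both cases contradict (4.4), so the on-site soliton is unique.

**Analyticity.** The implicit function theorem continues $q^\pm$ to an analytic local branch of even solutions. Nearby solutions remain positive and decreasing in $|x|$ on a large fixed window. Outside it $|u|^{p-1}<\omega$, so the maximum principle makes the tails positive and convex, hence decreasing. The branch thus consists of solitons, and Theorem 1 is proved. ∎

## 5. Ground states: proof of Theorem 2

We use three operations.

* The modulus $u\mapsto|u|$.
* For $u\ge0$, the rearrangement $u^*$ with $u_0^*\ge u_1^*\ge u^*_{-1}\ge u_2^*\ge\cdots$. It satisfies $\sum u_nu_{n+1}\le\sum u_n^*u_{n+1}^*$ [10, Theorem 371].
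* For exponentially decaying $u\ge0$, the real even sequence $u^\#$ with $\widehat{u^\#}=|\hat u|$.

The third is a variant of the Fourier rearrangement of Lenzmann and Sok [16], whose treatment of the equality case we follow; see also [9]. We have
$$\sum_nu_n^{p+1}=\frac1{(2\pi)^{p}}\int_{[-\pi,\pi]^p}\hat u(k_1)\cdots\hat u(k_p)\,\overline{\hat u(k_1+\dots+k_p)}\,dk\ \le\ \sum_n(u^\#_n)^{p+1}. \tag{5.1}$$
Thus each operation preserves $\|u\|_2$, does not increase $\|\nabla u\|_2$, and does not decrease $\|u\|_{p+1}$. Each maps a minimizer to a minimizer with the same three norms, and so with the same Euler–Lagrange equation.

Minimizers exist, because a normalized rearranged minimizing sequence is bounded by $C(1+|n|)^{-1/2}$ and is therefore precompact in $\ell^{p+1}$. Scale a minimizer so that $Au=|u|^{p-1}u$. Then $|u|=A^{-1}|u|^p>0$, and the equality $\|\nabla|u|\|_2=\|\nabla u\|_2$ forces $u$ to have constant phase. So we may assume $u>0$.

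The minimizer $u^\#$ also has constant phase, and $u_0^\#>0$, so $u^\#>0$. Its equation says that $(a-2\cos k)|\hat u|$ is a positive multiple of the $p$-fold convolution of $|\hat u|$. The analytic function $\hat u$ is nonzero almost everywhere, so this convolution is positive everywhere. Hence $\chi=\hat u/|\hat u|$ is continuous on $\mathbb R/2\pi\mathbb Z$, with $\chi(0)=1$.

Equality in (5.1) gives $\chi(k)\chi(l)=\chi(k+l)$. Therefore $\chi(k)=e^{-ikn_0}$ for an integer $n_0$. We conclude that *every positive minimizer is symmetric about a lattice site.*

Apply this to $u^*$. It is unimodal and symmetric about a site, so by Theorem 1 it is a translate of $q^+$. Hence $u$ attains its maximum $q_0^+$ exactly once, necessarily at its centre $n_0$. A symmetric solution of the recurrence is determined by its central value. So $u=q^+(\cdot-n_0)$. ∎

## 6. The slope condition: proof of Theorem 3

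Let $p=3$ and $q=q^+$. Put $L_+=A-3q^2$ and $L_-=A-q^2$.

**Proposition 6.1.** *For every $\omega>0$ and every nonzero $w\perp q$, we have $\langle L_+w,w\rangle>0$.*

By Proposition 2.2, we need only treat real even $w$.

### Step 1. Bounds on the profile

Define
$$y_n=q_n^2,\quad P_n=q_nq_{n+1},\quad\sigma_n=y_n+y_{n+1},\quad e_n=a-\sigma_n/P_n,\quad\kappa_n=e_n/P_n .$$
The equation $q_{n-1}+q_{n+1}=(a-y_n)q_n$ gives
$$P_{n-1}+P_n=y_n(a-y_n),\qquad P_{n-1}e_{n-1}-P_ne_n=\frac{P_{n-1}^2-P_n^2}{a-y_n}. \tag{6.1}$$
Sum the second identity. For $n\ge0$, it shows that $\kappa_n$ is the average of the decreasing positive numbers $1/(a-y_j)$, $j>n$, with weights $(P_{j-1}^2-P_j^2)/P_n^2$. Hence
$$1/a\le\kappa_n\le\kappa_0\le1/(a-y_1). \tag{6.2}$$

Put $t=q_1/q_0$, $s=1-t$ and $\delta=1-P_0$. The equations at $n=0$ and $n=1$ give
$$\omega=\frac{P_0}t-2s,\qquad y_1=tP_0,\qquad P_0=\frac{1-t^2}{1-\kappa_0t},\qquad P_1=(1-\delta^2)t^2-\delta(1-\delta). \tag{6.3}$$
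Since $a-y_1>1/t$, we have $\kappa_0<t$, and so $P_0<1$.

If $\kappa_0>\frac12$, then $P_0>2s(1+t)/(1+s)$. Using $(1+t)^2\ge4t$, we get
$$y_1-\omega=2s-\frac{s(1+t)P_0}{t}<\frac{2s(1-3s)}{1+s}\le\frac16 .$$
By (6.2), it follows that in all cases
$$\kappa_n\le\tfrac6{11}\qquad(n\ge0). \tag{6.4}$$

Thus $P_0\le11(1-t^2)/(11-6t)$. Since $\frac{11}3-8t+6t^3\ge\frac19$ on $[0,1]$, this implies
$$P_0\le\tfrac{22}5s,\qquad \delta\ge t^2-\tfrac13 . \tag{6.5}$$
Inserting the last inequality in (6.3) gives
$$y_1\le t(\tfrac43-t^2)<\tfrac35,\qquad P_n\le P_1\le\tfrac13+\tfrac23\delta^2-\delta^3<\tfrac25\quad(n\ge1). \tag{6.6}$$

### Step 2. Completing squares

Let $w\perp q$ be real, even and finitely supported. Put $\varphi=w/q$ and $h_n=\sum_{j\le n}q_jw_j$. Then $h$ is finitely supported, $h_{-1-n}=-h_n$, and $y_n\varphi_n=h_n-h_{n-1}$. Since $L_-q=0$,
$$\langle L_+w,w\rangle=\sum_nP_n(\varphi_n-\varphi_{n+1})^2-2\sum_n(h_n-h_{n-1})^2 .$$
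With $b_n=2P_n+\omega/3$, use
$$P_n(\varphi_n-\varphi_{n+1})^2\ge2b_nh_n(\varphi_n-\varphi_{n+1})-b_n^2h_n^2/P_n .$$
Summation by parts turns the sum of the first terms on the right into
$$\sum_n y_n^{-1}\big[(b_n+b_{n-1})(h_n-h_{n-1})^2+(b_n-b_{n-1})(h_n^2-h_{n-1}^2)\big].$$
By the first identity in (6.1), we obtain
$$\tfrac12\langle L_+w,w\rangle\ge\sum_nk_n(h_n-h_{n-1})^2+\sum_n\Big(\sigma_n-2e_n-2P_n-\frac{2\omega}3-\frac{\omega^2}{18P_n}\Big)h_n^2, \tag{6.7}$$
where $k_n=1+\omega-y_n+\omega/(3y_n)$. By (6.6), $k_n>0$ for $n\neq0$.

Let $d_n=q_n-q_{n+1}$, so that $d_n-d_{n-1}=q_n^3-\omega q_n$. We use the identity
$$(h_n-h_{n-1})^2=(d_n-d_{n-1})\Big(\frac{h_n^2}{d_n}-\frac{h_{n-1}^2}{d_{n-1}}\Big)+d_nd_{n-1}\Big(\frac{h_n}{d_n}-\frac{h_{n-1}}{d_{n-1}}\Big)^2 .$$
Its last term vanishes at $n=0$ and is nonnegative otherwise. We keep that term only at $n=\pm1$. Moreover $k_n(d_n-d_{n-1})=Z(q_n)$, where
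$$Z(\xi)=-\xi^5+(1+2\omega)\xi^3-(\tfrac23\omega+\omega^2)\xi-\frac{\omega^2}{3\xi}.$$
After another summation by parts, the first term of the identity contributes the divided difference $(Z(q_n)-Z(q_{n+1}))/(q_n-q_{n+1})$ to the coefficient of $h_n^2$. By reflection symmetry, (6.7) becomes
$$\tfrac14\langle L_+w,w\rangle\ge\sum_{n\ge0}c_nh_n^2+\frac{k_1}r(h_1-rh_0)^2,\qquad r=\frac{d_1}{d_0}=t+\delta(1+t). \tag{6.8}$$
Here, omitting the index $n$,
$$c=\frac{5\omega^2}{18P}-\frac{4\omega}3-\omega^2+2\sigma-P-2e+2\omega(\sigma+P)-(\sigma^2+\sigma P-P^2). \tag{6.9}$$

### Step 3. The coefficients with $n\ge1$

We show that **$c_n>0$ for $n\ge1$, and that $c_n\ge\frac34\omega^2$ if also $\omega\le1$.**

Write $\sigma=P(2+\eta)$. Then $\eta=\omega-\kappa P\in[0,\omega]$, and
$$c=\frac{5\omega^2}{18P}-\frac{4\omega}3-\omega^2+(3-2\kappa)P+6P\omega-5P^2+P\eta\,(2-5P+2\omega-P\eta).$$
By (6.4) and $P<\frac25$, the last term is at least $P(\omega-\frac6{11}P)(2-5P+(2-P)\omega)$. Using $P(2-5P)\le\frac15$, we find $c\ge\alpha\omega^2+\beta\omega+\gamma$, where
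$$\alpha=\frac5{18P}-(1-P)^2,\qquad\beta=-\frac43+8P-6.1P^2,\qquad\gamma=1.8P-5P^2 .$$

*Case $P\le\frac16$.* Here $\gamma>0$, $\alpha-\frac34\ge\frac5{18P}-\frac74+1.8P$, and $|\beta|\le\frac43-6.9P$. Multiplying out gives
$$4(\alpha-\tfrac34)\gamma-\beta^2\ge\tfrac29-36P^3>0 .$$
So $c>\frac34\omega^2$.

*Case $\frac16\le P<\frac25$.* Using $1/P\ge8-16P$, we have
$$E_1:=\alpha-\tfrac34+\beta+\gamma\ge-0.87+7.35P-12.1P^2>0,$$
$$E_2:=\beta+2\gamma=-\tfrac43+11.6P-16.1P^2>0 .$$
Both quadratics are concave, so their positivity is checked at the endpoints. Now
$$c-\tfrac34\omega^2\ge E_1\omega^2+(1-\omega)\big[E_2\omega+\gamma(1-\omega)\big].$$

Let $\omega\le1$. If $P\le0.36$, then $\gamma\ge0$ and the bracket is positive. If $P>0.36$, then $E_2>0.73$, $\gamma>-0.08$, and $\omega\ge\kappa P\ge P/a>0.12$. The bracket is again positive.

Let $\omega\ge1$. Since $P(1-P)^2\le\frac4{27}$, we have $\alpha\ge7/(54P)>0.3$. Also $\beta>-0.2$. So the polynomial $\alpha\omega^2+\beta\omega+\gamma$ increases on $[1,\infty)$ from the value $E_1+\frac34>0$.

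### Step 4. The central bond

The coefficient $c_0$ can be negative. We show that the form
$$\mathcal Q=c_0h_0^2+c_1h_1^2+\frac{k_1}r(h_1-rh_0)^2$$
is nevertheless positive definite. Substituting (6.3), $\sigma_0=P_0(t+1/t)$ and $e_0=P_0/t+t-1/t$ into (6.9) gives
$$c_0=\frac{5\omega^2}{18P_0}-\frac\omega3+s\,\Xi\ \ge\ -\frac{P_0}{10}+s\,\Xi,$$
where
$$\Xi=\frac2t-4+t+\delta\Big(2+2t-\frac1t\Big)+\delta^2\frac{(1+t)^2}t .$$

If $t\le\frac12$, then $\Xi\ge1/t-2+t\ge\frac12$. So $c_0\ge\frac14-\frac1{10}>0$, and $\mathcal Q$ is positive definite.

Let $t>\frac12$. By (6.3), $\omega\le P_0<1$. Hence $r\omega\le(3-2P_0)P_0\le\frac98$. By (6.6), $k_1\ge\frac25+\frac{14}9\omega\ge\frac{88}{45}\omega$. With Step 3, these bounds give
$$\omega^2\Big(\frac1{c_1}+\frac r{k_1}\Big)\le\frac43+\frac98\cdot\frac{45}{88}<2 .$$
Apply Cauchy–Schwarz to $rh_0=h_1-(h_1-rh_0)$. This yields
$$\mathcal Q\ge\big(c_0+\tfrac12r^2\omega^2\big)h_0^2 .$$

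We now use the inequality $\frac12r^2\omega^2\ge(1-t^2)r\omega-\frac12(1-t^2)^2$ and the identity
$$\Xi+(1+t)r\omega=\frac2t-3+2t^3+\delta(1+2t^2+2t^3).$$
They give $c_0+\frac12r^2\omega^2\ge s\Gamma-P_0/10$, where
$$\Gamma=G(t)+\delta(1+2t^2+2t^3),\qquad G(t)=\frac2t-\frac72-\frac t2+\frac{t^2}2+\frac{5t^3}2 .$$
The function $G$ is convex, with $G(\frac23)=\frac7{54}$ and $G'(\frac23)=-1$. So it decreases on $(0,\frac23]$, and $G(t)\ge\frac{43}{54}-t$. We check $s\Gamma>P_0/10$ in three ranges, using (6.5).

* If $t\le0.6$, then $s\Gamma\ge\frac25G(\frac35)=\frac{38}{375}>\frac1{10}$.
* If $0.6\le t\le0.7$, then $\delta\ge1.2t-\frac{52}{75}$ and $1+2t^2+2t^3>2.15$. So $s\Gamma\ge(1-t)(1.58t-0.695)$. This concave function exceeds $\frac1{10}$ at both endpoints.
* If $t\ge0.7$, then $\Gamma\ge\frac{43}{54}-t+2.6(t^2-\frac13)>\frac12$, while $P_0/10\le0.44s$.

Thus $\mathcal Q>0$ when $h_0\ne0$. If $h_0=0$ and $h_1\ne0$, then $\mathcal Q>0$ by Step 3.

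Finitely supported sequences are dense in the even part of $q^\perp$, and each $h_n$ is continuous in $w$. By Fatou's lemma, (6.8) holds for all even $w\perp q$. Its right side is positive unless $h=0$, that is, unless $w=0$. Proposition 6.1 is proved. ∎

### Conclusion of the proof of Theorem 3

Let $v=\partial_\omega q$ and $M=\langle q,v\rangle$. Then $L_+v=-q$ and $\langle L_+v,v\rangle=-M$. Proposition 6.1 excludes $M=0$. If $M<0$, then $\ell^2=\mathbb Rv\oplus q^\perp$ is an $L_+$-orthogonal sum of positive subspaces, contradicting $n(L_+)=1$. So $M>0$.

On $q^\perp$, the form of $L_+$ is strictly positive by Proposition 6.1. So is that of $L_-$, because $L_-q=0$ and $q>0$. Both forms are coercive there, since the essential spectra start at $\omega$. Thus the conserved functional $H+\omega\|\cdot\|_2^2$ has a coercive Hessian on the mass constraint, modulo phase. This implies orbital stability [8].

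For each $\mu>0$, the energy $H$ has a minimizer $u$ of mass $\mu$, and $H(u)<0$ [23]. It solves $-\Delta u+\omega u=|u|^2u$ with $\omega\mu=\frac12\|u\|_4^4-H(u)>0$. The three operations of Section 5 preserve such minimizers and their three norms, so the argument there applies unchanged. Hence $u=q_\omega^+$ up to phase and translation. Since $M>0$ for all frequencies, $\mu$ determines $\omega$. ∎

## 7. Multi-pulses: proof of Theorem 4

Let $N$ be the smallest gap. Below, $o(1)$ refers to $N\to\infty$, and $c,C>0$ are independent of $N$. For $m=1$, all error terms vanish.

**Existence.** Choose cutoffs with $\sum\chi_j^2=1$, with $\chi_j=1$ within distance $N/3$ of $x_j$, and with $\nabla\chi_j=O(1/N)$. For any $\phi=\sum s_jQ_j+o(1)$, put $L_+=A-3\phi^2$ and $L_-=A-\phi^2$. Let $L^j_\pm$ be the corresponding operators at $Q_j$. Then $\chi_jL_\pm=L^j_\pm\chi_j+o(1)$ in operator norm. Hence
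$$\begin{aligned}\|L_\pm w\|^2&=\sum_j\|L_\pm^j\chi_jw\|^2+o(1)\|w\|^2,\\ \langle L_\pm w,w\rangle&=\sum_j\langle L_\pm^j\chi_jw,\chi_jw\rangle+o(1)\|w\|^2.\end{aligned} \tag{7.1}$$
By Theorem 1, $L_+$ has a uniformly bounded inverse. The sum $\sum s_jQ_j$ solves $A\phi=\phi^3$ up to an error $o(1)$. The contraction principle gives a real solution $\phi=\sum s_jQ_j+o(1)$, unique in a ball of fixed radius.

**Indices.** Let $m_-$ be the number of off-site pulses, and let $\nu$ be the number of sign changes in $(s_1,\dots,s_m)$. The negative eigenfunctions of the operators $L^j_+$ are asymptotically orthogonal approximate eigenfunctions of $L_+$. So
$$n(L_+)\ge m+m_- .$$

On a maximal interval where $\phi$ has a fixed strict sign, a maximum point of $|\phi|$ satisfies $\phi^2\ge\omega$. Such points lie in bounded windows about the $x_j$, and $\phi$ has sign $s_j$ throughout the $j$th window. Also, the two neighbours of any zero of $\phi$ have opposite signs. Therefore $\phi$ changes sign exactly $\nu$ times. Since $L_-\phi=0$, Sturm's oscillation theorem [22, Chapter 4] gives
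$$\ker L_-=\operatorname{span}\phi,\qquad n(L_-)=\nu .$$

**Reduction.** The linearized equation is $\dot u=L_-v$, $\dot v=-L_+u$. Its generator is a compact perturbation of a skew-adjoint operator, so its spectrum off the imaginary axis consists of isolated eigenvalues. Let $\Pi$ be the orthogonal projection onto $\mathcal X=\phi^\perp$, and put
$$T=\Pi L_+|_{\mathcal X},\qquad B=(L_-|_{\mathcal X})^{-1}.$$
Eliminating $v$ shows that $\lambda\neq0$ is an eigenvalue if and only if $T+\lambda^2B$ has nontrivial kernel.

**Instability.** We use the index comparison of [7], applied to in-phase pulses in [13]. Suppose $m_->0$ or $\nu<m-1$. Then
$$n(T)\ge m+m_--1>\nu=n(B).$$
For $\tau\ge0$, the essential spectrum of $T+\tau B$ lies in $[\omega,\infty)$. Its Morse index exceeds $\nu$ for small $\tau$ and equals $\nu$ for large $\tau$. So it has a kernel for some $\tau>0$, and $\sqrt\tau$ is an eigenvalue.

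In the rotating frame, DNLS is a smooth ODE in $\ell^2$. The strong unstable manifold theorem gives a nonconstant solution tending to $\phi$ as $t\to-\infty$. This solution does not lie on the circle of equilibria $e^{i\theta}\phi$, so $\phi$ is orbitally unstable.

**Spectral stability.** Suppose $m_-=0$ and $\nu=m-1$. By (7.1) and the coercivity proved in Section 6,
$$\langle L_\pm w,w\rangle\ge c\|w\|^2-C\sum_j|\langle w,Q_j\rangle|^2 . \tag{7.2}$$
Also $L_-Q_j=o(1)$. Hence $L_-$ has $m$ eigenvalues of size $o(1)$, and the rest of its spectrum lies in $[c,\infty)$. The spectral subspace $\mathcal E$ of these $m$ eigenvalues is $o(1)$-close to $\operatorname{span}\{Q_j\}$. One of them is $0$, and the other $m-1$ are negative because $n(L_-)=m-1$.

Split $\mathcal X=\mathcal X_-\oplus\mathcal X_+$, with $\mathcal X_-=\mathcal E\cap\phi^\perp$ and $\mathcal X_+=\mathcal E^\perp$. The operator $B$ preserves this splitting. As quadratic forms:

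* on $\mathcal X_+$, we have $0<B\le C$, and $T\ge c/2$ by (7.2);
* on $\mathcal X_-$, we have $B\le-K_N$ with $K_N\to\infty$, and $T<0$ because $\langle L_+Q_i,Q_j\rangle=-2\|q^+\|_4^4\,\delta_{ij}+o(1)$.

Since $T$ is uniformly bounded, $T-\tau_0B$ is positive definite for a fixed small $\tau_0>0$ and all large $N$.

Suppose $(T+\lambda^2B)u=0$ with $u\ne0$. If $\lambda^2\notin\mathbb R$, then $\langle Tu,u\rangle=\langle Bu,u\rangle=0$, contradicting $T-\tau_0B>0$. If $\lambda^2>0$, write $u=u_++u_-$ and pair the equation with $u_+-u_-$. Taking real parts gives
$$0=\langle(T+\lambda^2B)u_+,u_+\rangle-\langle(T+\lambda^2B)u_-,u_-\rangle>0,$$
again a contradiction. So the whole spectrum lies on the imaginary axis. ∎
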